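\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}{Corollary}[subsection]
\newtheorem{slem}{Lemma}[subsection]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[subsection]
\newcommand{\me}{\mathrm{e}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\av}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\begin{document}
\title{Long-Time Asymptotics of Dark Solitons of the Defocusing Non-Linear
Schr\"odinger Equation with Finite-Energy Initial Data: Acoustic Drift and
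Renormalised Position Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The position, phase and partial mass of every dark soliton of
$\mi u_t+u_{xx}-2(|u|^2-1)u=0$ are determined as $t\to\pm\infty$ for arbitrary
initial data of finite energy. No smallness, weighted decay or spectral
condition is imposed, and there may be infinitely many solitons. The position is
the sum of a uniform motion, a renormalised scattering shift, and an explicit
drift given by the initial mass and momentum in the soliton's backward sound
cone. The error tends to zero in mean and is $o(|t|^{1/3})$ at all times. The
drift is $o(|t|^{1/2})$, which is optimal. For integrable perturbations of the
background the error tends to zero and Vartanian's position-shift formula holds.
Repulsive Coulomb tails produce a logarithmic drift, whose coefficient is found.
\end{abstract}

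\section{Introduction}
A dark soliton in a normally dispersive optical fibre is a travelling dip in a
continuous wave. It keeps its shape and speed when it meets other solitons or
radiation, but each encounter displaces it, and the accumulated displacement
fixes its arrival time. The standard model is the Cauchy problem
\begin{equation}\label{nls}
\mi u_t+u_{xx}-2(|u|^2-1)u=0,\qquad u(x,0)=u_o(x).
\end{equation}
Its natural phase space is the energy class
$\cE:=\{u\in H^1_{\rm loc}(\R);\ u_x\in L^2,\ |u|^2-1\in L^2\}$. For
$u_o\in\cE$ there is a unique solution in $u_o+C(\R;H^1)$. It conserves the
energy and is, on bounded time intervals, an $H^1$-limit of smooth solutions
\cite{Gallo}.

Zakharov and Shabat \cite{ZS} computed the displacements for pure
multi-solitons. Vartanian \cite{V} added the continuum. For Schwartz
perturbations of the background whose reflection coefficient satisfies
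$\sup|r|<1$, he obtained $u$ and the partial masses along each soliton, and a
formula for the position shift (Theorems 2.2.3 and 2.2.4 and Corollary 2.2.2 of
\cite{V}). Cuccagna and Jenkins \cite{CJ} removed the condition on $r$ and
treated $u_o-\tanh\in H^{4,4}$. Liu and Xu \cite{LX} reduced the requirement to
$\langle x\rangle^3(u_o-\tanh),\langle x\rangle u_o'\in L^2$, for generic data.
Holmer and Zhang \cite{HZ} gave a global description, including a finite shift,
for a class of small localised perturbations of one soliton. The sonic and
supersonic regions were studied by Wang and Fan \cite{WF}.

All these works need weighted decay. In the energy class, B\'ethuel, Gravejat
and Smets \cite{BGS} and Gravejat and Smets \cite{GS} proved asymptotic
stability of one soliton under small perturbations, and Holmer and Malik
\cite{HM} added space-time estimates. Their results give convergence of the
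velocity, but leave the position undetermined up to a sublinear drift. Such
drifts are known to occur for the Korteweg--de Vries equation: Martel and Merle
\cite{MM} constructed one of order $\sqrt{\ln t}$, and \cite{KdV} contains an
example with a Coulomb tail and a logarithmic displacement. The transport of
dark solitons by a mean flow is also familiar from formal modulation theory
\cite{SHE}.

This paper finds the trajectory for every $u_o\in\cE$. Write $\eta:=|u|^2-1$ and
$J:=\Im(\overline u u_x)$. The centre of the soliton with velocity
$v_j\in(-2,2)$ obeys, as $t\to\pm\infty$,
\begin{equation}\label{main}
X_j(t)=v_jt+\int_{(v_j-2)t}^0\frac{(\eta+J)(x,0)}{2(2-v_j)}\md x
-\int_0^{(v_j+2)t}\frac{(\eta-J)(x,0)}{2(2+v_j)}\md x+x_j^\pm+\varepsilon_j(t).
\end{equation}
The constants $x_j^\pm$ are explicit and finite, even when the series and the
integral in the formula of \cite{V} diverge. The error tends to zero outside a
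set of times of density zero. It tends to zero without exception for a class of
data that contains all $L^1$ perturbations of the background. The rates of
convergence known for weighted data are not claimed here.

Jost solutions need not exist in $\cE$, so Weyl functions take the place of the
Riemann--Hilbert problem. Several tools are adapted from earlier work: sum rules
for $L^2$ potentials \cite{DK,KS}, renormalisation of the transmission
coefficient \cite{KL}, the hyperbolic geometry of Weyl functions \cite{BP}, and
the pairing of two semicontinuity bounds with a trace identity, as in Szeg\H{o}
asymptotics \cite{PY}. The centre is defined as the median of a bound state, as
in \cite{HZ}.

Section~2 introduces the spectral data and states the results. Section~3
expresses the position and phase through two acoustic potentials evaluated at
the soliton. Section~4 solves the equations for these potentials asymptotically.
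Appendix~A treats $t\to-\infty$, and Appendix~B contains two auxiliary
computations.

\section{The Spectral Data and Summary of Results}
\begin{center}\textsc{Notational Conventions}\end{center}
\begin{enumerate}
\item[(1)] $e:=|u_x|^2+\eta^2$, $E[u]:=\int e\md x$ and $S:=\eta^2+2|u_x|^2$, so
that $e\le S\le2e$. The norm $\|u\|_\infty$ is bounded in terms of $E[u]$.
Positive constants $C,c$ do not depend on $x$ or $t$.
\item[(2)] $\Sigma:=\R\setminus(-1,1)$. On $\C\setminus\Sigma$,
$\kappa=\kappa(\lambda):=\sqrt{1-\lambda^2}$ with $\Re\kappa>0$. On $\Sigma$,
$k=k(z):=\sgn(z)\sqrt{z^2-1}$.
\item[(3)] $\cE_c$ is the set of $u\in\cE$ that are constant near $+\infty$ and
near $-\infty$. For $-\infty\le y_1\le y_2\le\infty$, the \emph{piece}
$u_{[y_1,y_2]}$ equals $u$ on $[y_1,y_2]$. Beyond a finite endpoint $y$, where
$|u(y)|\ge\frac12$ is required, its argument is constant and its modulus goes
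linearly to $1$ over a unit interval, then stays there. Such a \emph{cap} has
$J=0$, $\int|\eta|=O(|\eta(y)|)$ and energy $O(\eta(y)^2)$.
\item[(4)] $\chi=\chi_0^4$, with $\chi_0\in C_c^\infty(-1,1)$ real and even and
$\int\chi=1$. Further, $\chi_R:=R^{-1}\chi(\cdot/R)$, and $f^R:=\chi_R*f$
(convolution in $x$).
\item[(5)] Weak convergence of measures is tested on bounded continuous
functions. For positive measures, $\mu_n\to\mu$ weakly whenever
$\limsup\mu_n(\R)\le\mu(\R)$ and $\liminf\int f\md\mu_n\ge\int f\md\mu$ for all
$0\le f\in C_c(\R)$.
\end{enumerate}

\subsection{The Lax Pair and the Trace Identities}
Equation \eqref{nls} is the compatibility condition of
\begin{equation}\label{lax}
\psi_x=\begin{pmatrix}-\mi\lambda&u\\ \overline u&\mi\lambda\end{pmatrix}\psi,
\qquad
\psi_t=\begin{pmatrix}-2\mi\lambda^2-\mi\eta&2\lambda u+\mi u_x\\
2\lambda\overline u-\mi\overline u_x&2\mi\lambda^2+\mi\eta\end{pmatrix}\psi.
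\end{equation}
By smooth approximation, \eqref{lax} has a continuous fundamental matrix, entire
in $\lambda$, the second equation holding for almost every $x$. Each unit
interval contains an $x$ with $\int_0^t|u_x|\md\tau\le Ct$. Hence
$|\psi(x,t)|\le\me^{C(1+|t|)}|\psi(x,0)|$, and square integrability on a
half-line is preserved in time.

The first equation is $L\psi=\lambda\psi$ for a self-adjoint Dirac operator $L$,
and
\begin{equation}\label{H}
H:=L^2-1=-\partial_x^2+V,\qquad
V=\begin{pmatrix}\eta&u_x\\ \overline u_x&\eta\end{pmatrix}\in L^2.
\end{equation}
Thus the spectrum of $L$ in $(-1,1)$ consists of isolated simple eigenvalues
$\lambda_n=\cos\phi_n$, $\phi_n\in(0,\pi)$. Put $\kappa_n:=\sin\phi_n$ and
$v_n:=-2\lambda_n$. The corresponding soliton is $U_n(x-v_nt)$, where
\[U_n(y):=\lambda_n+\mi\kappa_n\tanh(\kappa_ny).\]

For $\lambda\in\C_+$, let $\psi^\pm$ be the solutions of \eqref{lax} that are
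square integrable at $\pm\infty$, normalised by $\psi_2^+=\psi_1^-=1$ at
$(0,0)$. Since
\begin{equation}\label{flux}
(|\psi_2|^2-|\psi_1|^2)_x=-2\Im(\lambda)|\psi|^2,
\end{equation}
the Weyl functions $s_+:=\psi_1^+/\psi_2^+$ and $s_-:=\psi_2^-/\psi_1^-$ map
$\C_+$ analytically into the unit disc. They extend across $(-1,1)$ with
unimodular values there, and depend continuously on $u$ under bounded, locally
uniform convergence. Using boundary values on $\Sigma$, set
\[|r|:=\frac{|s_+-\overline{s_-}|}{|1-s_+s_-|},\qquad
\ell:=-\tfrac12\ln(1-|r|^2).\]
For real $\lambda$ the fundamental matrix lies in $SU(1,1)$, so $\ell$ is
independent of $(x,t)$. For decaying data, $|r|$ is the modulus of the usual
reflection coefficient. Define
\[
\mathrm d\mu:=\tfrac83\sum_n\kappa_n^3\delta_{\lambda_n}
+\tfrac8\pi|zk|\ell\,1_\Sigma\md z,\qquad
\mathrm dm:=-2\sum_n\kappa_n\delta_{\lambda_n}+\tfrac2\pi|z/k|\ell\,1_\Sigma\md z,
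\]
and, with $\kappa_z:=\kappa(z)$ and
$g(\lambda,z):=\ln|(1-\lambda z+\kappa\kappa_z)/(\lambda-z)|$, the kernels
\[
\begin{array}{c|c|c}
&|z|<1&z\in\Sigma\\ \hline
v(z)&-2z&-4z+2/z\\[3pt]
h(z)&-\dfrac3{4(1+z)}&-\dfrac{1+2z}{4z(1+z)}\\[10pt]
\varpi(z)&\dfrac3{4\kappa_z^3}\Big(z\kappa_z-\arctan\dfrac{\kappa_z}z\Big)
&-\dfrac1{2z}\\[10pt]
K(\lambda,z)&\dfrac3{8\kappa_z^3}\Big(\kappa_z\Re\dfrac{1+\lambda z}\kappa
-g(\lambda,z)\Big)
&-\Re\Big[\dfrac1{8z\kappa}\Big(\dfrac1{z-\lambda}+2\lambda\Big)\Big]
\end{array}
\]
The velocity $v$ is a decreasing homeomorphism of $\R$. Taylor expansion at
$z=\pm1$ shows that $K$ is continuous, and bounded in $z$, away from
$z=\lambda$, locally uniformly in $\lambda\in\C\setminus\Sigma$. Likewise
$\varpi$ is bounded, and continuous except at $0$, where the arctangent is taken
to be $\pi/2$. The jump of $\frac83\kappa_z^3\varpi$ there is $2\pi$.
Consequently $\exp(\mi\int\varpi\md\mu)$ is continuous under weak convergence of
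measures of the form $\mu$.

\begin{slem}\label{classical}
Let $u\in\cE_c$, $\sigma=\pm1$ and $\lambda\in\C_+$. Let $|a(\lambda)|$ be the
limit of $|\me^{\kappa x}\psi_2^+|$ at $-\infty$ divided by its limit at
$+\infty$. Then
\begin{gather}
E[u]=\mu(\R),\qquad\int(\eta+\sigma J)\md x=\int h(\sigma z)\md\mu,\label{tr1}\\
\frac{u(-\infty)}{u(+\infty)}=\me^{\mi\int\varpi\md\mu-\mi\int J\md x},\qquad
\ln|a(\lambda)|=\Re\int\frac{\eta-\lambda J}{2\kappa}\md x
+\int K(\lambda,z)\md\mu.\label{tr2}
\end{gather}
\end{slem}
\begin{proof}
These are the classical identities \cite[Part I, Ch.~I]{FT} in other variables;
see Appendix~B for $H^1$ regularity. Regard $\ell$ as a function of
$\zeta\in\R$ through $z=\frac12(\zeta+\zeta^{-1})$, and set
$c_p:=-\frac2p\sum_n\sin(p\phi_n)+\frac1\pi\int\ell\zeta^{p-1}\md\zeta$. The
classical identities are $c_1=\int\eta$, $c_2=-\int J$, $c_3=E+\int\eta$, the
phase relation
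$\arg(u(-\infty)/u(+\infty))=-2\sum\phi_n+\frac1\pi\int\ell\md\zeta/\zeta$, and
the Poisson--Jensen formula $\ln|a(\lambda)|=\Omega_\lambda(\R)$, where
\[\mathrm d\Omega_\lambda:=-\sum_ng(\lambda,\lambda_n)\delta_{\lambda_n}
+\frac1\pi\Re\frac{\kappa}{k(z)(z-\lambda)}\,\ell\,1_\Sigma\md z.\]
Pairing $\zeta$ with $\zeta^{-1}$ gives $\int\eta=m(\R)$,
$\int J=\frac12\int v\md m$, $E=\mu(\R)$ and the first formula in \eqref{tr2}.
The rest follows from the algebraic identities
\begin{equation}\label{kern}
h(\sigma z)\md\mu=\Big(1+\frac{\sigma v}2\Big)\md m,\qquad
K(\lambda,z)\md\mu=\mathrm d\Omega_\lambda
-\Re\frac{1-\lambda v/2}{2\kappa}\md m.\qedhere
\end{equation}
\end{proof}

The conservation laws of mass and momentum define continuous potentials $M$ and
$\Pi$, vanishing at $(0,0)$, by
\[M_x=\eta,\quad M_t=-2J,\qquad\Pi_x=J,\quad\Pi_t=-2\eta-S+\tfrac12\eta_{xx}.\]
The \emph{acoustic potentials} $W_\sigma:=M+\sigma\Pi$, $\sigma=\pm1$, satisfy
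\begin{equation}\label{ac}
(\partial_t+2\sigma\partial_x)W_\sigma=-\sigma(S-\tfrac12\eta_{xx}),\qquad
W_\sigma(x,0)=W^o_\sigma(x):=\int_0^x(\eta+\sigma J)(y,0)\md y.
\end{equation}
Where $u\neq0$, one has $(\Pi-\arg u)_x=\eta J/|u|^2$, which is integrable near
$\pm\infty$. Hence $\me^{\mi\gamma}:=\lim_{x\to+\infty}u\me^{-\mi\Pi}$ exists.
It is independent of $t$, because the changes in $u$, $M$ and $\Pi$ over a fixed
time tend to zero as $|x|\to\infty$.

\subsection{Summary of Results}
Let $u_o\in\cE$, and fix an eigenvalue $\lambda_j\in(-1,1)$. Let $\Psi_j$ be the
solution of \eqref{lax} whose initial value is a normalised eigenfunction. Its
norm is conserved, by \eqref{dens} below. Define the centre $X_j(t)$ and the
values of the potentials there by
\[\int_{-\infty}^{X_j(t)}|\Psi_j(x,t)|^2\md x=\tfrac12,\qquad
M_j(t):=M(X_j(t),t),\qquad\Pi_j(t):=\Pi(X_j(t),t).\]
When the mass is finite, $-M_j(t)$ is the partial mass
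$\int_{X_j(t)}^\infty\eta\md x$, up to a constant. The norming constants are
renormalised as follows:
\[C_j^\pm:=\lim_{x\to\pm\infty}|\Psi_j(x,0)|
\exp\Big(\pm\kappa_jx\pm\frac{(M-\lambda_j\Pi)(x,0)}{2\kappa_j}\Big).\]

\begin{thm}\label{T1}
For every $u_o\in\cE$, $\mu(\R)=E[u_o]$, the limits $C_j^\pm$ exist in
$(0,\infty)$, and $X_j\in C^1$. As $t\to\pm\infty$, $X_j'(t)\to v_j$,
\[u(X_j(t)+\cdot,t)-\me^{\mi\vartheta_j^\pm(t)}U_j\to0
\quad\text{in }H^1_{\rm loc}(\R),\]
and
\begin{equation}\label{law1}
X_j(t)=v_jt-\frac{M_j(t)-\lambda_j\Pi_j(t)}{2\kappa_j^2}+y_j^\pm+o(1),
\end{equation}
where
\begin{align*}
\vartheta_j^\pm(t)&:=\Pi_j(t)+\gamma+\kappa_j\lambda_j-\phi_j
+\int_{\pm(\lambda_j-z)>0}\varpi\md\mu,\\
y_j^\pm&:=\frac1{2\kappa_j}\Big(\ln\frac{C_j^+}{C_j^-}
\pm\int_{z\ne\lambda_j}\sgn(\lambda_j-z)K(\lambda_j,z)\md\mu\Big).
\end{align*}
\end{thm}

\begin{thm}\label{T2}
For $u_o\in\cE$, $\sigma=\pm1$ and $\pm t>0$, write
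\begin{gather}
M_j(t)+\sigma\Pi_j(t)=W_\sigma^o((v_j-2\sigma)t)\pm A_{j,\sigma}
+\varepsilon_{j,\sigma}(t),\label{law2}\\
A_{j,\sigma}:=\sigma\Big(\int_{\sigma(z-\lambda_j)>0}h(\sigma z)\md\mu
-\kappa_j(1-\sigma\lambda_j)\Big),\notag
\end{gather}
where the integrand is bounded. Then
\begin{equation}\label{err}
\lim_{T\to\infty}\frac1T\int_{-T}^T|\varepsilon_{j,\sigma}(t)|\md t=0,\qquad
\varepsilon_{j,\sigma}(t)=o(|t|^{1/3}).
\end{equation}
Consequently \eqref{main} holds with
$x_j^\pm:=y_j^\pm\mp\sum_\sigma A_{j,\sigma}/(4+4\sigma\lambda_j)$ and with
$\varepsilon_j$ satisfying \eqref{err}. In particular
$X_j(t)=v_jt+o(|t|^{1/2})$.
\end{thm}

\begin{thm}\label{T3}
Suppose in addition that $\sum_n\kappa_n<\infty$ and that, for $\sigma=\pm1$,
\begin{equation}\label{slow}
\lim_{\delta\downarrow0}\ \limsup_{|x|\to\infty}\ \sup_{|y-x|\le\delta|x|}
|W_\sigma^o(y)-W_\sigma^o(x)|=0.
\end{equation}
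Then $\varepsilon_{j,\sigma}(t)\to0$ and $\varepsilon_j(t)\to0$ as
$t\to\pm\infty$.
\end{thm}

\begin{cor}\label{C1}
Let $u_o\in\cE$ have limits at $\pm\infty$, let the improper integrals
$\int_0^{\pm\infty}\eta(x,0)\md x$ converge, and let $\sum_n\kappa_n<\infty$.
These conditions hold if $u_o-u_\pm\in L^1(\R_\pm)$ for some constants $u_\pm$.
Then $m$ has finite variation, and $X_j(t)-v_jt$ and $\vartheta_j^\pm(t)$
converge as $t\to\pm\infty$. The partial masses satisfy
\[\int_{X_j(t)+y}^{+\infty}\eta\md x\to
m(\{z;\,\pm(\lambda_j-z)>0\})-\kappa_j(1-\tanh\kappa_jy).\]
The difference of the two limits of $X_j(t)-v_jt$ is
\[\Delta x_j=\sum_{n\ne j}\frac{\sgn(\lambda_n-\lambda_j)}{\sin\phi_j}
\ln\left|\frac{\sin\frac12(\phi_j+\phi_n)}{\sin\frac12(\phi_j-\phi_n)}\right|
+\Big(\int_0^{\infty}-\int_{-\infty}^0\Big)
\frac{\ln(1-|r|^2)}{\zeta^2-2\zeta\cos\phi_j+1}\frac{\mathrm d\zeta}{2\pi},\]
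and the series and the integral converge absolutely.
\end{cor}
This is the formula of \cite[Corollary 2.2.2]{V}. The next corollary shows that
finite shifts can cease to exist just beyond integrability.

\begin{cor}\label{C2}
Let $u_o\in\cE$ and $u_o'\in L^1$, and let $|u_o|^2-1-c_\pm/|x|$ be integrable
near $\pm\infty$, with $c_\pm\ge0$. Then, as $t\to+\infty$,
\[X_j(t)=v_jt+\Big(\frac{c_-}{2(2-v_j)}-\frac{c_+}{2(2+v_j)}\Big)\ln t
+\mathrm{const}+o(1).\]
\end{cor}

\begin{thm}\label{T4}
Let $0<\omega(t)\to0$ as $t\to+\infty$. Each of the following occurs for some
$u_o\in\cE$ and some eigenvalue $\lambda_j$:
\[\text{\rm(i)}\ \limsup_{t\to+\infty}
\frac{|X_j(t)-v_jt|}{\omega(t)t^{1/2}}=\infty;\qquad
\text{\rm(ii)}\ \limsup_{t\to+\infty}
\frac{|\varepsilon_{j,+1}(t)|}{\omega(t)t^{1/3}}=\infty.\]
\end{thm}

\begin{rem}
By (ii), neither the averaging nor the exponent $1/3$ in \eqref{err} can be
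dispensed with for the errors in \eqref{law2}. Optimality of $1/3$ is not
claimed for their combination $\varepsilon_j$.
\end{rem}

\begin{rem}\label{refl}
Sections 3 and 4 treat $t\to+\infty$. They use the reflection
$u(x,t)\mapsto u(-x,t)$, which replaces $(M,\Pi)(x)$ by $(-M,\Pi)(-x)$ and
$\lambda$ by $-\overline\lambda$, and exchanges $|\psi_2^+|$ and $|\psi_1^-|$.
\end{rem}

\section{The Renormalised Position and Phase}
This section proves Theorem \ref{T1}. The main step is to identify the spectral
data of the part of the solution that lies to the right of a ray.

Mollification of \eqref{ac} gives, for $R\ge1$,
\begin{equation}\label{moll}
W_\sigma^R(y+2\sigma t,t)-W_\sigma^R(y,0)
=-\sigma\int_0^tS^R(y+2\sigma\tau,\tau)\md\tau+O(tR^{-5/2}).
\end{equation}
Also $S^R\le C/R$ and $|W_\sigma(x,t)-W_\sigma(y,t)|\le C|x-y|^{1/2}$. Taking
$R=1+t$ yields
\begin{equation}\label{sqrt}
|M(x,t)|+|\Pi(x,t)|\le C(1+|x|+t)^{1/2}.
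\end{equation}

For $\lambda\in\C_+$, let $s_0:=-\kappa-\mi\lambda$, the value of $s_+$ for
$u\equiv1$. Set
\begin{gather*}
w:=s_+-s_0u,\qquad\rho:=\overline us_+-s_0=s_0\eta+\overline uw,\qquad
q:=\overline u_xw-\rho^2,\\
\Lambda_x[u]:=\Re\frac1{2\kappa}\Big(\int_x^\infty q\md y+\rho(x)
-\tfrac12s_0\eta(x)\Big),\qquad
\Lambda[u]:=\Re\frac1{2\kappa}\int_\R q\md y,\\
\Theta(x,t;\lambda):=\kappa(x+2\lambda t)+\frac{M-\lambda\Pi}{2\kappa},\qquad
F^\pm:=\me^{\pm\Theta}\psi^\pm.
\end{gather*}

\begin{lem}\label{L1}
Uniformly for $\lambda$ in bounded subsets of $\C_+$,
\begin{equation}\label{local}
|w(x)|\le\frac C{(\Im\lambda)^{1/2}}\int_x^\infty
\me^{-(y-x)\Im\lambda}\sqrt{e(y)}\md y,\qquad|q|\le C(e+|w|^2).
\end{equation}
Moreover,
\begin{equation}\label{F}
\ln|F_2^+(x,t;\lambda)|=\Lambda_x[u(t)]-\Lambda_0[u_o].
\end{equation}
In particular, away from $\lambda=\pm1$, $\ln|F_2^+|$ and $\ln|F_1^-|$ are
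$O((\Im\lambda)^{-3})$, uniformly in $(x,t)$.
\end{lem}
\begin{proof}
By \eqref{lax}, $\partial_xs_+=-2\mi\lambda s_++u-\overline us_+^2$ and
\[(\ln\psi_2^+)_x=-\kappa+\rho,\qquad
(\ln\psi_2^+)_t=2\lambda(-\kappa+\rho)-\mi\overline u_xs_++\mi\eta.\]
As $s_0^2+2\mi\lambda s_0=1$, it follows that
$w_x=(2\kappa-\rho)w-s_0(\eta s_++u_x)$. Hence
\[w(x)=s_0\int_x^\infty\me^{-\kappa(y-x)}\frac{\psi_2^+(y)}{\psi_2^+(x)}
(\eta s_++u_x)(y)\md y.\]
For $y\ge x$, Gronwall's inequality and \eqref{flux} give
$|\psi^+(y)|^2\le C\int_x^\infty|\psi^+|^2\le C|\psi_2^+(x)|^2/\Im\lambda$.
Since $\Re\kappa\ge\Im\lambda$, \eqref{local} follows.

Differentiating $\rho=s_0\eta+\overline uw$ gives
\begin{equation}\label{rho}
\rho_x-2\kappa\rho=\eta+(\mi\kappa-\lambda)J+\tfrac12s_0\eta_x+q.
\end{equation}
Divide by $2\kappa$ and take real parts. This shows that
$\ln|F_2^+|-\Lambda_x$ is independent of $x$. As $x\to+\infty$, $\Lambda_x\to0$,
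while the time derivative of $\chi*\ln|F_2^+|$ stays bounded and tends to zero
for each $t$. So the difference is independent of $t$ as well, and it can be
evaluated at $(0,0)$. The last assertion follows from Young's inequality and
Remark \ref{refl}.
\end{proof}

\begin{lem}\label{L2}
For $u\in\cE$, $\ln(1-|s_\pm|^2)$ is locally integrable in the interior of
$\Sigma$, and
\begin{equation}\label{sum}
E[u]=\mu(\R),\qquad\Lambda[u]=\int K(\lambda,z)\md\mu,\qquad
\lim_{-\infty}u\me^{-\mi\Pi}
=\me^{\mi\int\varpi\md\mu}\lim_{+\infty}u\me^{-\mi\Pi}.
\end{equation}
\end{lem}
\begin{proof}
For $u\in\cE_c$ this follows from Lemma \ref{classical} and \eqref{rho}. In
general, put $u_Y:=u_{[-Y,Y]}$. Then $E[u_Y]\to E[u]$, and
$\Lambda[u_Y]\to\Lambda[u]$ by \eqref{local}. It therefore suffices to show that
$\mu[u_Y]\to\mu[u]$ weakly.

Let $d(\alpha,\beta):=\operatorname{artanh}
|(\alpha-\beta)/(1-\overline\alpha\beta)|$ be the hyperbolic distance in the
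disc. As $d^{-2}\ln\cosh d$ decreases, $d_*:=(\ln\cosh d)^{1/2}$ is a complete,
M\"obius-invariant metric, and $\sqrt\ell=d_*(s_+,\overline{s_-})$. Comparing,
at a point $y$, the Weyl functions of $u$ with those of the two caps gives
\begin{equation}\label{tri}
\big|\ell[u]^{1/2}-\ell[u_{[-\infty,y]}]^{1/2}\big|
\le\ell[u_{[y,\infty]}]^{1/2}+\ell[u_{[y,y]}]^{1/2}.
\end{equation}
In the same way, for $Y<Y'$, the $d_*$-distance between the values at $x=0$ of
$s_+[u_Y]$ and $s_+[u_{Y'}]$ may be computed at $x=Y$. It is at most
$\ell[u_{[Y,Y']}]^{1/2}+\ell[u_{[Y,Y]}]^{1/2}$, which tends to zero in
$L^2(\Sigma,|zk|\mathrm dz)$ by \eqref{tr1}. So $s_+[u_Y]$ converges in the
corresponding $L^2$ metric. The limit is $s_+[u]$, because the analytic
extensions converge boundedly. The same holds for $s_-$. This proves the
integrability claim, and also $\ell[u_Y]\to\ell[u]$ in $L^1(|zk|\mathrm dz)$.

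Using eigenfunctions as trial vectors shows that each $\lambda_n$ is a limit of
eigenvalues of $L[u_Y]$. The Schatten norm $\|A_-\|_{3/2}$ of the negative part
of an operator is subadditive, by Ky Fan's inequalities. The Lieb--Thirring
inequality \cite{LT} gives
$\|(-\partial_x^2+V)_-\|_{3/2}\le C\|V\|_2^{4/3}$. Apply these facts to
\[H[u_Y]=(1-\delta)H[u]
+\delta\big(-\partial_x^2+V[u]+\delta^{-1}(V[u_Y]-V[u])\big),\]
and let $Y\to\infty$, then $\delta\to0$. The result is
$\limsup\sum\kappa_n[u_Y]^3\le\sum\kappa_n[u]^3$. By Convention (5), the atomic
parts converge too.
\end{proof}

The following case of the Levinson--Sj\"oberg--Domar theorem \cite{Domar} will
be used: subharmonic functions on a planar domain that are bounded above by
$C|\Im\lambda|^{-3}$ are uniformly bounded above on its compact subsets.

\begin{lem}\label{L3}
The functions $F^\pm$ are holomorphic and bounded, uniformly in $(x,t)$, in a
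disc about $\lambda_j$. Moreover,
\begin{equation}\label{loc}
|\Psi_j(x,t)|\le C\exp\big(-\kappa_j|x-v_jt|+C(1+|x|+t)^{1/2}\big).
\end{equation}
\end{lem}
\begin{proof}
The functions $\psi^\pm$ extend across $(-1,1)$ together with $s_\pm(0,0)$. The
conjugation symmetry of \eqref{lax} gives
$|F^\pm(\overline\lambda)|=|F^\pm(\lambda)|/|s_\pm(0,0;\lambda)|$. Thus
$\ln|F^\pm|\le C|\Im\lambda|^{-3}$ near $\lambda_j$, and the theorem just quoted
applies. At $\lambda_j$, both $\psi^+$ and $\psi^-$ are constant multiples of
$\Psi_j$. So $|\Psi_j|\le C\me^{-|\Theta|}$, and \eqref{sqrt} gives \eqref{loc}.
\end{proof}

\begin{prop}\label{P1}
For bounded continuous $f$, as $t\to+\infty$,
\begin{equation}\label{vel}
\int f(x/t)e(x,t)\md x\to\int f(v(z))\md\mu.
\end{equation}
If $\xi_1<\xi_2\le\infty$ are not soliton velocities, then
$\mu[u(t)_{[\xi_1t,\xi_2t]}]$ converges weakly to the restriction of $\mu$ to
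$\{\xi_1<v(z)<\xi_2\}$.
\end{prop}
\begin{proof}
Let $\xi\notin\{v_n\}$. Take any $y=y(t)=\xi t+o(t)$ with $\eta(y,t)\to0$; such
points exist because $\eta$ is bounded in $L^2$. Write
$u^>:=u(t)_{[y,\infty]}$. The first claim is that
\begin{equation}\label{lsc}
\liminf\int f\md\mu[u^>]\ge\int_{v(z)>\xi}f\md\mu,\qquad0\le f\in C_c(\R).
\end{equation}
If $v_n>\xi$, then $\|(L[u^>]-\lambda_n)\Psi_n(t)\|_2\to0$ by \eqref{loc}. So an
eigenvalue of $L[u^>]$ tends to $\lambda_n$. This accounts for the atoms.

For the continuous part, let $I$ be a compact interval in the interior of
$\Sigma$ on which $v(z)>\xi$. Let $\tilde s$ be the value of $s_-[u^>]$ at $y$.
It is obtained from a constant-potential value by crossing one cap, so
$|\tilde s|\le1-c$ on a rectangle in $\overline{\C_+}$ with base $I$. Up to a
factor, the solution of \eqref{lax} that equals $(1,\tilde s)^T$ at $(y,t)$ is
$\varphi=\psi^-+G\psi^+$, where
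\[G=\frac{\psi_1^-}{\psi_2^+}\,
\frac{\tilde s-s_-}{1-\tilde ss_+}\bigg|_{(y,t)}.\]
For real $\lambda$, the quotient
$\mathsf r(\varphi):=(\varphi_2\overline{\psi_2^+}
-\varphi_1\overline{\psi_1^+})/\det(\varphi,\psi^+)$ is independent of $(x,t)$.
Evaluating it at $(y,t)$ and at $(0,0)$ shows that, on $I$,
\[|\mathsf r(\varphi)|=|r[u^>]|,\quad|\mathsf r(\psi^-)|=|r[u_o]|,\quad
\mathsf r(\varphi)=\mathsf r(\psi^-)+G\Gamma,\quad
\Gamma:=\frac{1-|s_+|^2}{1-s_+s_-}\bigg|_{(0,0)}.\]
In particular $|G\Gamma|\le2$. By Lemma \ref{L2}, there is a bounded outer
function $\Phi$ on $\C_+$ with $|\Phi|=|\Gamma|/2$ on $I$.

The function $\Theta(y,t;\cdot)$ is purely imaginary on $I$. Therefore
$G\Phi\me^{-2\Theta}$ has modulus at most $1$ almost everywhere on $I$. For each
fixed $t$ it is bounded on the rectangle. So $\ln^+|G\Phi\me^{-2\Theta}|$,
extended by zero below $I$, is subharmonic. By Lemma \ref{L1} it is at most
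$C|\Im\lambda|^{-3}$, and hence it is locally bounded, uniformly in $t$.

On $I$, by \eqref{sqrt},
\[-\mi\partial_z\Theta=\frac zk\,(y-v(z)t)+O(t^{1/2})\le-ct.\]
Since $\partial_\lambda^2\Theta=O(t)$, it follows that
$|G\Phi|\le C\me^{-ct\Im\lambda}$ near each interior point of $I$. Thus $G\Phi$
tends to zero boundedly there, and its boundary values tend to zero weak-$*$.
Therefore $\mathsf r(\varphi)\to\mathsf r(\psi^-)$ weak-$*$ in $L^\infty(I)$.
The function $-\ln(1-|\mathsf r|^2)$ is convex, and weak lower semicontinuity
completes the proof of \eqref{lsc}.

By reflection, the analogue of \eqref{lsc} holds for $u(t)_{[-\infty,y]}$ and
$\{v(z)<\xi\}$. The energies of the two pieces add up to
$E[u_o]+o(1)=\mu(\R)+o(1)$. By Lemma \ref{L2} and Convention (5), both measures
converge weakly. In particular $\int_y^\infty e\md x\to\mu(v>\xi)$, which
implies \eqref{vel}.

By \eqref{vel}, $\int_x^{x+1}e$, and hence $\eta$, tends to zero uniformly for
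$x/t$ in any compact set free of soliton velocities. So $y=\xi t$ is an
admissible choice. For $\xi_2<\infty$, apply \eqref{tri} to
$u(t)_{[\xi_1t,\infty]}$ at $\xi_2t$. This gives the lower bound on the
continuous part, \eqref{loc} gives it on the atoms, and \eqref{vel} gives the
total mass.
\end{proof}

\begin{lem}\label{L4}
Let $\xi_1<v_j<\xi_2$, where $[\xi_1,\xi_2]\subset(-2,2)$ contains no other
soliton velocity. There are real $\alpha(t)$ such that, with
$U:=\me^{\mi\alpha(t)}U_j(x-X_j(t))$,
\[\int_{\xi_1t}^{\xi_2t}\big(|u_x-U_x|^2+(|u|^2-|U|^2)^2\big)\md x\to0,\]
and $u-U\to0$ uniformly for bounded $x-X_j(t)$. Furthermore $X_j\in C^1$,
$X_j'\to v_j$, and $|\Psi_j(X_j(t),t)|^2\to\kappa_j/2$.
\end{lem}
\begin{proof}
Write $\Psi=\Psi_j$, with components $\psi_1,\psi_2$. From \eqref{lax},
\begin{equation}\label{dens}
(|\Psi|^2)_t=\big(4\lambda_j|\Psi|^2-4\Im(u\overline{\psi_1}\psi_2)\big)_x.
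\end{equation}
So $\|\Psi\|_2=1$ for all $t$, $X_j\in C^1$, and $X_j'$ is the value at $x=X_j$
of $-4\lambda_j+4\Im(u\overline{\psi_1}\psi_2)/|\Psi|^2$.

Let $t_n\to\infty$. By \eqref{H},
$\kappa_j^2\le\|V\|_2\|\Psi\|_\infty$. Hence, by \eqref{loc}, a maximum point
$x_n$ of $|\Psi(t_n)|$ satisfies $x_n/t_n\to v_j$. Along a subsequence, the
translates of $u(t_n)$ and $\Psi(t_n)$ by $x_n$ converge locally uniformly to
some $u_*\in\cE$ and to a non-zero eigenfunction $\Psi_*$ of $L[u_*]$, with
eigenvalue $\lambda_j$. By \eqref{vel}, the energy in $[\xi_1t,\xi_2t]$ tends to
$\frac83\kappa_j^3$. Lemma \ref{LB} then shows that $u_*$ is a rotated translate
of $U_j$. No energy is lost in the limit, so the weak $L^2$ convergence of
$(u_x,\eta)$ on the interval is strong.

Next take a cut-off $\theta$ with $|\theta'|\le1/b$, supported in
$[\xi_1t_n,\xi_2t_n]\cap\{|x-x_n|\ge b\}$, and equal to $1$ at distance at least
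$b$ from the complement of that set. Then
\[\|(\theta\Psi)_x\|_2^2+\kappa_j^2\|\theta\Psi\|_2^2
\le C\|V\|_{L^2(\operatorname{supp}\theta)}\|\theta\Psi\|_{H^1}^2+b^{-2}.\]
For large $b$ and $n$ the first term on the right is absorbed. Together with
\eqref{loc}, this gives $\|\Psi_*\|_2=1$. So $|\Psi_*|^2$ is a translate of
$\frac12\kappa_j\sech^2(\kappa_jx)$, and $X_j(t_n)-x_n$ tends to its centre. The
formula for $X_j'$ tends to its value for the exact soliton, namely $v_j$. The
sequence $t_n$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\lambda\in\C_+$, and split the integral in $\Lambda_{X_j(t)}[u(t)]$ at
$X_j(t)+b$ and at $\xi_2t$. By Lemma \ref{L4}, the first part and the boundary
terms tend to their values for $U_j$. By Lemma \ref{L4} and \eqref{local}, the
middle part is small for large $b$. Again by \eqref{local}, the last part is
$\Lambda[u(t)_{[\xi_2t,\infty]}]+o(1)$. Thus \eqref{F}, Lemma \ref{L2} and
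Proposition \ref{P1} give
\begin{equation}\label{Flim}
\ln|F_2^+(X_j(t),t;\lambda)|\to\Lambda_0[U_j]-\Lambda_0[u_o]
+\int_{z<\lambda_j}K(\lambda,z)\md\mu.
\end{equation}

To reach $\lambda=\lambda_j$, use the following consequence of Montel's theorem.
If holomorphic functions are uniformly bounded near $\lambda_j$ and their moduli
converge on $\C_+$, then their moduli at $\lambda_j$ converge to the boundary
value of that limit. By Lemma \ref{L3}, this applies to $F_2^+(x,0;\cdot)$ as
$x\to+\infty$. It shows that $C_j^+\in[0,\infty)$ exists and that
$\exp(-\Lambda_0[u_o])\to C_j^+/|\Psi_j(0,0)|$ as $\lambda\to\lambda_j$.

For $U_j$ one has $M=-\kappa_j\tanh\kappa_jx$ and $\Pi=-\lambda_jM$, so the same
argument gives $\exp(-\Lambda_0[U_j])\to2\exp(-\frac12(1+\lambda_j^2))$. Now
apply it to \eqref{Flim}, and then reflect. With
$\Theta_j(t):=\Theta(X_j(t),t;\lambda_j)$, one obtains, for both signs and as
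$t\to+\infty$,
\[|\Psi_j(X_j(t),t)|\,\me^{\pm\Theta_j(t)}\to
\tfrac12\me^{(1+\lambda_j^2)/2}\,C_j^\pm
\exp\int_{\pm(\lambda_j-z)>0}K(\lambda_j,z)\md\mu.\]
The product of the two left-hand sides tends to $\kappa_j/2$, so $C_j^\pm>0$.
Their quotient gives $\Theta_j(t)\to\kappa_jy_j^+$, which is \eqref{law1}.

For the phase, apply the last identity in \eqref{sum} to
$u(t)_{[\xi_2t,\infty]}$. It shows that the argument of $u\me^{-\mi\Pi}$ at
$\xi_2t$ tends to $\gamma+\int_{z<\lambda_j}\varpi\md\mu$, modulo $2\pi$.
Between $X_j+b$ and $\xi_2t$, this argument changes by at most $C\int e$, which
is small for large $b$ and $t$. At $X_j+b$ it is close to
$\alpha(t)+\phi_j-\Pi_j(t)-\kappa_j\lambda_j$. Hence
$\alpha-\vartheta_j^+\to0$ modulo $2\pi$.
\end{proof}

\section{Asymptotic Solution of the Acoustic Equations}
By Remark \ref{refl}, it suffices to take $\sigma=+1$. Write $W=W_{+1}$,
$X=X_j$, $A=A_{j,+1}$, $\varepsilon=\varepsilon_{j,+1}$ and
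$\cD=\partial_t+2\partial_x$. Note that
\begin{equation}\label{comb}
\frac{M-\lambda_j\Pi}{2\kappa_j^2}
=\sum_{\sigma=\pm1}\frac{W_\sigma}{4(1+\sigma\lambda_j)}.
\end{equation}
So \eqref{main} follows from \eqref{law1} and \eqref{law2}.

\begin{lem}\label{L5}
$X(t)=v_jt+o(t^{1/2})$ and $\varepsilon(t)=o(t^{1/3})$.
\end{lem}
\begin{proof}
Use \eqref{moll} with $y=X(t)-2t$ and $R=\delta t^{2/3}$. At time
$\tau=\alpha t$, $0<\alpha<1$, the mollifier is supported where
$x/\tau=2-(2-v_j)/\alpha+o(1)$. By \eqref{vel}, the energy there tends to zero
for all but countably many $\alpha$. So the integral in \eqref{moll} is
$o(t/R)$. Removing the mollifiers costs $C\delta^{1/2}t^{1/3}$, and $\delta$ is
arbitrary. Hence $W(X,t)=W^o(X-2t)+o(t^{1/3})$, and similarly for $\sigma=-1$.

Since $(W^o_\sigma)'\in L^2$, one has $W^o_\sigma(x)=o(|x|^{1/2})$. The first
assertion now follows from \eqref{law1}. It implies
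$W^o(X-2t)-W^o((v_j-2)t)=O(t^{1/4})$, which gives the second.
\end{proof}

To find the constant $A$, one needs the local structure of the radiation. Put
$\|f\|_*:=\limsup_{t\to\infty}\|f(\cdot,t)\|_{L^1}$. Call $f$ \emph{negligible}
if there is a sector $-Ct\le x\le-2t$ such that, for every $\delta>0$ and for
large $t$, $f=\partial_xf_1+f_2$, with $f_1,f_2$ supported in that sector,
$\|f_1\|_*<\infty$ and $\|f_2\|_*\le\delta$.

Where $u\ne0$, differentiation of $\Pi-\arg u$ gives the conservation law
\begin{equation}\label{PQ}
P_t+Q_x=B_{xx},\qquad P:=\frac{\eta J}{|u|^2},\quad
Q:=S+\frac{\eta_x^2/4-J^2}{|u|^4},\quad B:=\frac{\eta\eta_x}{2|u|^2}.
\end{equation}

\begin{lem}\label{L6}
Let $\theta\in C_c^\infty(-\infty,-2)$, and define $z=z(x/t)$ by $v(z)=x/t$. The
product of $\theta(x/t)$ with each of
\[e-2z^2\eta^2,\qquad S-(4z^2-1)\eta^2,\qquad P+z\eta^2,\qquad
Q-(4z^2-2)\eta^2\]
is negligible.
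\end{lem}
\begin{proof}
Consider a piece $u(t)_{[\xi_1t,\xi_2t]}$ with $\xi_2<-2$ and
$v^{-1}([\xi_1,\xi_2])=[z_0-\delta,z_0+\delta]$. Let $\mu'$ be the restriction
of $\mu$ to the latter interval. Until the last paragraph of the proof, all
functions refer to this piece.

Its energy on unit intervals tends to zero uniformly. So, for fixed
$\lambda\in\C_+$, \eqref{local} shows that $\eta,w,\rho\to0$ uniformly and
$q\to0$ in $L^2$. Denote the unitary Fourier transform by a hat, and its
variable by $p$. Then \eqref{rho} gives, up to $o(1)$ in $L^2$,
\[\hat\rho=\frac{(1+\mi s_0p/2)\hat\eta-\mi s_0\hat J}{\mi p-2\kappa}.\]
Also $q=|u|^{-2}(\frac12\eta_x-\mi J)(\rho-s_0\eta)-\rho^2$. Put
$z_p:=(1+p^2/4)^{1/2}$ and $N:=\Re(\hat\eta\overline{\hat J})$. Plancherel's
theorem, after symmetrisation in $p$, yields
\begin{align*}
\int q\md x&=\int\Big(\frac{z_p^2|\hat\eta|^2+|\hat J|^2-2\lambda N}
{4(\lambda^2-z_p^2)}+(\lambda-\mi\kappa)N\Big)\md p+o(1)\\
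&=\int\Big(\frac1{4z(\lambda-z)}-\frac{\lambda-\mi\kappa}{2z}\Big)\md\nu_t+o(1).
\end{align*}
Here $\nu_t$ is the sum of the images of
$\frac12|z_p\hat\eta\mp\hat J|^2\mathrm dp$ under $p\mapsto\pm z_p$. Thus
$\Lambda=\int K\md\nu_t+o(1)$. On the other hand $\Lambda\to\int K\md\mu'$, by
Lemma \ref{L2} and Proposition \ref{P1}.

Let $\nu$ be a vague limit point of $\nu_t$. The analytic function
$\int(\frac1{z-\lambda}+2\lambda)z^{-1}\md(\nu-\mu')$ is then a purely imaginary
multiple of $\kappa$. It is real on $(-1,1)$, so it vanishes, and Stieltjes
inversion gives $\nu=\mu'$. Moreover $|u_x|^2=(J^2+\eta_x^2/4)/|u|^2$, so
$\nu_t(\R)=E+o(1)\to\mu'(\R)$. Hence $\nu_t\to\mu'$ weakly. Since $\mu'$ is
supported near $z_0>1$, it follows, with $k_0=k(z_0)$, that
\[\limsup\big(\|J+z_0\eta\|_2^2+\|\eta_{xx}+4k_0^2\eta\|_{H^{-1}}^2\big)
\le C\delta^2\mu'(\R).\]
Write $\eta_{xx}+4k_0^2\eta=g_0+\partial_xg_1$, where
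$\|g_0\|_2^2+\|g_1\|_2^2$ obeys the same bound. Then
\[\eta_x^2-4k_0^2\eta^2=(\eta\eta_x-\eta g_1)_x-\eta g_0+\eta_xg_1.\]
So, apart from the derivative of a function bounded in $L^1$, each of
$J^2-z_0^2\eta^2$, $\eta J+z_0\eta^2$ and $\eta_x^2-4k_0^2\eta^2$ has
$\|\cdot\|_*\le C\delta\mu'(\R)$.

Cover $\operatorname{supp}\theta$ by such intervals, with overlap at most two,
and sum using a smooth partition of unity in $x/t$. Derivatives of the cut-offs
contribute $O(1/t)$, and replacing $z_0$ by $z$ costs $O(\delta)$. Hence $J^2$,
$\eta J$ and $\eta_x^2$ may be replaced by $z^2\eta^2$, $-z\eta^2$ and
$4(z^2-1)\eta^2$, with negligible errors. As $|u|\to1$ uniformly in the sector,
the Lemma follows.
\end{proof}

\begin{prop}\label{P2}
Set $\av f:=\limsup_{T\to\infty}T^{-1}\int_T^{2T}|f|\md t$. Then
$\av\varepsilon=0$.
\end{prop}
\begin{proof}
The source in \eqref{ac} is integrated along the backward characteristic, using
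a mollifier that widens at the dispersive rate. For a large constant $R_0$, let
$R(\tau):=(R_0^3+\tau)^{1/3}$ and
\[\cI[f](t):=\int_0^tf^{R(t-\tau)}(X(t)-2t+2\tau,\tau)\md\tau.\]
Differentiation along the characteristic gives
\begin{equation}\label{char}
f^{R_0}(X(t),t)-f^{R(t)}(X(t)-2t,0)
=\cI[\cD f]-\int_0^tR'\,\partial_Rf^R\md\tau,
\end{equation}
where $R'=\frac13R^{-2}$ and $|\partial_Rf^R|\le|f_x|^R$.

\emph{Step 1: bounds for $\cI$.} Let $f$ be bounded in $L^1_x$. For fixed
$(x,\tau)$, put $\alpha(t):=(X(t)-2t+2\tau-x)/R(t-\tau)$. Since $X'\to v_j<2$,
one has $\alpha'\le-c/R$ whenever $|\alpha|\le1$ and $t,R_0$ are large. So
$\int\chi(\alpha)R^{-1}\md t\le C$, and Fubini's theorem gives
\begin{equation}\label{Ib}
\av{\cI[f]}\le C\|f\|_*,
\end{equation}
with $C$ independent of $R_0$. If $f$ is supported in $x\le-2\tau$, only times
with $t-\tau\ge ct$ contribute. There $R\ge ct^{1/3}$, and the same argument
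gives $\av{\cI[\partial_xf]}=0$. Thus $\av{\cI[f]}=0$ for negligible $f$. Also,
for large $t$, $\cI[f]$ involves only the values of $f$ in $x\le\xi_2\tau$, with
$\xi_2$ as in Lemma \ref{L4}.

\emph{Step 2: reduction to $\cI[S]$.} Take $f=W$ in \eqref{char}. Because
$(\chi'')^2\le C\chi$, both $|R'\partial_RW^R|$ and $|\eta_{xx}^R|$ are at most
$CR^{-2}(S^R)^{1/2}$. As $\int_0^\infty R^{-4}\md\tau=3/R_0$, the
Cauchy--Schwarz inequality gives
\[\big|W^{R_0}(X,t)-W^{R(t)}(X-2t,0)+\cI[S]\big|\le CR_0^{-1/2}\cI[S]^{1/2}.\]
By Lemma \ref{L4}, $W(X+y,t)-W(X,t)\to-\kappa_j(1-\lambda_j)\tanh\kappa_jy$.
This limit is odd, so $W^{R_0}(X,t)-W(X,t)\to0$. By Lemma \ref{L5}, for
$t\in[T,2T]$ and $T$ large,
\[|W^{R(t)}(X-2t,0)-W^o((v_j-2)t)|
\le\int_{|y-(v_j-2)t|\le\sqrt T}|(W^o)'|\md y.\]
The mean of the right-hand side is at most $C\|(W^o)'\|_{L^2(|y|\ge cT)}\to0$.
Therefore
\begin{equation}\label{red}
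\av\varepsilon\le\av{\cI[S]+A}+CR_0^{-1/2}.
\end{equation}

\emph{Step 3: solitons.} Let $v_n\le v_j$, and let
$S_n:=3\kappa_n^4\sech^4(\kappa_n\cdot)$ be the density $S$ of $U_n$. Then
\[\cI[S_n(x-X_n)]=\int S_n(y)\int_0^t\frac{\chi(\alpha)}R\md\tau\md y,\qquad
\alpha:=\frac{X(t)-2t+2\tau-X_n(\tau)-y}{R(t-\tau)}.\]
The range $|y|>\sqrt t$ contributes $o(1)$. For $|y|\le\sqrt t$ and
$|\alpha|\le1$, one has $\tau\ge ct$, and so
$R\,\partial_\tau\alpha=2-v_n+O(R_0^{-2})+o(1)$. At $\tau=0$, $\alpha<-1$. At
$\tau=t$, $\alpha>1$ if $n\ne j$, while $\alpha=-y/R_0$ if $n=j$. Hence, up to a
relative error $O(R_0^{-2})+o(1)$, the integral equals
\[\frac{4\kappa_n^3}{2-v_n}=2\kappa_n(1-\lambda_n)
=-h(\lambda_n)\mu(\{\lambda_n\})\]
for $n\ne j$. For $n=j$ it equals half of this, since $\chi$ and $S_j$ are even.

\emph{Step 4: radiation.} Let $\theta$ be as in Lemma \ref{L6}, and put
\[\beta(x/t):=2zh(z)\theta(x/t),\qquad
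Z(x,t):=\int_{-\infty}^x\beta(y/t)P(y,t)\md y.\]
The function $Z$ vanishes for $x<-Ct$. So only times $\tau\ge ct$ enter
\eqref{char}, and at those times $u\ne0$ on the support of $\beta$. By
\eqref{PQ},
\[\cD Z=\beta\,(2P-Q+B_x)
+\frac1t\int_{-\infty}^x\beta'(y/t)\Big(Q-\frac ytP-B_y\Big)\md y.\]
Now $2zh(z)(2-2z-4z^2)=4z^2-1$ and $4z^2-2+zv(z)=0$. By Lemma \ref{L6}, the
first term therefore differs from $\theta S$ by a negligible function, and the
integrand of the second is negligible. The second term, restricted to $x\le2t$,
consequently has $\|\cdot\|_*=0$. Step 1 gives
$\av{\cI[\theta S]-\cI[\cD Z]}=0$.

In \eqref{char} with $f=Z$, the last integral is $O(t^{-2/3}\cI[S])$. The
left-hand side is $\int\beta P\md x$ for large $t$. By Lemma \ref{L6} and
\eqref{vel},
\[\int\beta P\md x=-\int\frac{\beta e}{2z}\md x+o(1)
\to-\int\theta(v)h\md\mu.\]
Hence $\av{\cI[\theta S]+\int\theta(v)h\md\mu}=0$.

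\emph{Step 5: summation.} Given $\delta>0$, choose $0\le\theta\le1$ and finitely
many $\lambda_n\ge\lambda_j$, including $\lambda_j$, so that
$\theta(v)\mathrm d\mu$ and these atoms carry all but $\delta$ of
$\mu([\lambda_j,\infty))$. By \eqref{vel} and Lemma \ref{L4}, the function
$S-\theta S-\sum S_n(x-X_n)$, restricted to $x\le\xi_2t$, has
$\|\cdot\|_*\le2\delta$. Since $h$ is bounded on $[\lambda_j,\infty)$, Steps 1,
3 and 4 give $\av{\cI[S]+A}\le C\delta+CR_0^{-2}$. Let $\delta\to0$ and
$R_0\to\infty$ in \eqref{red}.
\end{proof}

Summing over dyadic intervals, and using Lemma \ref{L5}, proves Theorem
\ref{T2}. The exceptional times are removed by means of the following
monotonicity property.

\begin{lem}\label{L7}
Suppose $\sum\kappa_n<\infty$. Let $y_1\le y_2$ and $t$ be such that
$\int_{y_1-1}^{y_2+1}e\md x\le\delta$. Then, uniformly as $\delta\to0$,
\[\sum_n\kappa_n[u(t)_{[y_1,y_2]}]=o(1),\qquad W(y_2,t)-W(y_1,t)\ge-o(1).\]
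\end{lem}
\begin{proof}
Let $\mathsf N(\varkappa):=\#\{n;\,\kappa_n>\varkappa\}$. In the quadratic form
of $H$ for the piece, impose Dirichlet conditions at $y_1-1$, $y_1$, $y_2$ and
$y_2+1$. This has codimension $8$. The operators on the outer half-lines are
non-negative, and so are those on the caps when $\eta(y_1),\eta(y_2)$ are small.
Hence, by the min-max principle,
\begin{equation}\label{count}
\mathsf N[u(t)_{[y_1,y_2]}]\le\mathsf N[u_o]+8.
\end{equation}
By \eqref{tr1}, every $\kappa_n$ of the piece is at most $C\delta^{1/3}$. So
their sum is at most $\int_0^{C\delta^{1/3}}(\mathsf N[u_o]+8)\md\varkappa=o(1)$.
Finally, $h\ge0$ for $z<-1$ and $|h|\le\frac38$ for $z\ge1$. By \eqref{tr1}, the
piece therefore has $\int(\eta+J)\ge-4\sum\kappa_n-C\delta$, and the caps
contribute $O(\delta^{1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The function $(v-2)h$ equals $\frac32$ on $(-1,1)$ and $2-1/(2z^2)$ on $\Sigma$.
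So Lemmas \ref{L4} and \ref{L6}, with \eqref{vel}, give
$\int f(x/t)S\md x\to\int f(v)(v-2)h\md\mu$ for $f\in C_c(-\infty,2)$.

Take $\delta$ small, $\xi=v_j\pm2\delta$ and $R=\delta t$, and use \eqref{moll}
with $y=(\xi-2)t$. The integral there tends to
\[\int_0^1\!\!\int\chi_\delta\big(\xi-2+(2-v)\alpha\big)(v-2)h\md\mu\md\alpha
=-\int_{v(z)<\xi}h\md\mu.\]
Thus
\[W^R(\xi t,t)=W^R((\xi-2)t,0)+A\mp\kappa_j(1-\lambda_j)+o(1).\]
Apply Lemma \ref{L7} between $X\pm b$ and the points in the support of the
mollifier. Letting $t\to\infty$ and then $b\to\infty$, and using Lemma
\ref{L4}, one finds
\[\pm\big(W^R(\xi t,t)-W(X,t)\big)\ge-\kappa_j(1-\lambda_j)-o(1).\]
Combining the last two relations gives
\[\pm\varepsilon(t)\le\pm\big(W^R((\xi-2)t,0)-W^o((v_j-2)t)\big)+o(1).\]
Now let $t\to\infty$, then $\delta\to0$, and use \eqref{slow}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C1} and \ref{C2}]
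Suppose $u_o=u_*+f$ with $u_*'\in L^1$ and $f\in L^2$. Integration by parts in
\eqref{H} gives $H\ge-\frac12\partial_x^2-\eta_--|u_*'|-2|f|^2$. By Weidl's
inequality \cite{W}, the negative eigenvalues $E_n$ of $-\partial_x^2-V_0$
satisfy $\sum|E_n|^{1/2}\le C\|V_0\|_1$. Hence $\sum\kappa_n<\infty$ whenever
$\eta_-\in L^1$. This covers $L^1$ perturbations, and also Corollary \ref{C2}.
In the latter case $W_\sigma^o(x)=\pm c_\pm\ln|x|+\mathrm{const}+o(1)$ as
$x\to\pm\infty$. So \eqref{slow} holds, and Theorem \ref{T3} gives the result.

In Corollary \ref{C1}, $W_\sigma^o$ has limits at $\pm\infty$, because $M$,
$\arg u_o$ and $\Pi-\arg u_o$ do. Theorem \ref{T3} then gives the convergence
assertions. Next, as $Y,Y'\to\infty$, both the mass and $\sum\kappa_n$ of
$(u_o)_{[Y,Y']}$ tend to zero, the latter by Lemma \ref{L7}. As the mass equals
$m(\R)$, so does $\int\ell|z/k|\md z$ for this piece. The same holds at
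$-\infty$. The proof of Lemma \ref{L2} now shows that
$\ell[u_Y]\to\ell[u_o]$ in $L^1(|z/k|\mathrm dz)$. By \eqref{count}, also
$\sum\kappa_n[u_Y]\to\sum\kappa_n$. So $m$ has finite variation, and \eqref{tr1}
holds for $u_o$.

The partial-mass formula follows from \eqref{law2} and \eqref{tr1}. The same two
equations show that $W_\sigma(X_j(t),t)$ decreases in total, between $t=-\infty$
and $t=+\infty$, by $\int\sgn(\lambda_j-z)h(\sigma z)\md\mu$. With \eqref{law1},
\eqref{comb} and \eqref{kern}, this gives
\[\Delta x_j=\frac1{\kappa_j}\int_{z\ne\lambda_j}
\sgn(\lambda_j-z)\md\Omega_{\lambda_j}.\]
In the variables $\phi_n$ and $\zeta$, this is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $u_*\in\cE_c$ be a long piece of the black soliton. Put
$u_o=u_*\sqrt{1+b}$, where $b\ge0$ is small and supported far to the left. Then
$L$ has an eigenvalue with $|\lambda_j|\le\frac12$, and $\eta=b$, $J=0$ on
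$\operatorname{supp}b$. Take $T_1$ large, and let $T_n$ increase so fast that
$T_{n+1}\ge4T_n$ and $n^3(T_n^{-1/12}+\sup_{t\ge T_n/8}\omega(t))\to0$. Both
choices of $b$ below lie in $H^1$.

(i) Let $b=\sum n^{-1}T_n^{1/2}\chi_{T_n/2}(x+T_n)$. At $t=2T_n$, the first
integral in \eqref{main} is at least $cn^{-1}T_n^{1/2}$. The second is bounded,
and the error is $o(T_n^{1/3})$.

(ii) Let $b=\sum n^{-1}T_n^{1/3}\chi_{T_n^{2/3}}(x+T_n)$. Write $T=T_n$,
$R=T^{1/2}$ and $I=\{y;\,|y+T|\le T^{2/3}\}$. For $y\in I$, let
$t(y)\in[T/4,2T]$ solve $X(t)-2t=y$. By \eqref{moll} and Lemma \ref{L5},
\[\int_0^{t(y)}S^R(y+2\tau,\tau)\md\tau
\le D:=\sup_{[T/4,2T]}|\varepsilon|+CT^{1/4}.\]
Suppose $D\le T^{1/3}/(4n)$. By \eqref{moll}, for every $\tau\le T/4$, the
function $W^R(\cdot+2\tau,\tau)$ then increases across $I$ by at least
$T^{1/3}/(2n)$. The Cauchy--Schwarz inequality gives
$\int_IS^R(y+2\tau,\tau)\md y\ge cn^{-2}$. Integrating in $\tau$, one obtains
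$|I|D\ge cn^{-2}T$. So $D\ge cn^{-2}T^{1/3}$ in either case, and (ii) follows.
\end{proof}

\appendix
\section*{Appendix A. Asymptotic Analysis as $t\to-\infty$}
The function $\overline{u(x,-t)}$ also solves \eqref{nls}. Passing to it
reflects $\mu$, and replaces
$(\lambda_j,\phi_j,\gamma,U_j)$ by $(-\lambda_j,\pi-\phi_j,-\gamma,
-\overline{U_j})$. It replaces $X_j(t)$ by $X_j(-t)$ and $W_\sigma(x,t)$ by
$W_{-\sigma}(x,-t)$, and it preserves $C_j^\pm$. For real $\lambda$,
$K(-\lambda,-z)=K(\lambda,z)$, and $\varpi$ is odd away from $0$. Hence $y_j^+$
is replaced by $y_j^-$, $A_{j,\sigma}$ by $-A_{j,-\sigma}$, and
$\vartheta_j^+(t)$ by $\pi-\vartheta_j^-(-t)$, modulo $2\pi$. The results of
Sections 3 and 4, applied to this solution, are the assertions for the lower
sign.

\section*{Appendix B. Two Auxiliary Computations}
\setcounter{section}{2}\setcounter{lem}{0}
\emph{Regularity in Lemma \ref{classical}.} The product representation of $a$,
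and with it the Poisson--Jensen and phase formulae, uses no derivatives of $u$.
Smoothness enters only in the expansion at large $\lambda$, for which $H^1$
suffices. Take $\lambda\to\mi\infty$ along the imaginary axis, and put
$\epsilon=(2\mi\lambda)^{-1}$. The Riccati equation reads
$s_+=\epsilon(1+\epsilon\partial_x)^{-1}(u-\overline us_+^2)$, where
$(1+\epsilon\partial_x)^{-1}$ is convolution with an approximate identity. Since
$(1+\epsilon\partial_x)^{-1}u=u-\epsilon u_x
+\epsilon^2\partial_x(1+\epsilon\partial_x)^{-1}u_x$, one integration by parts
gives
\[\int\rho\md x=\epsilon\int\eta-\mi\epsilon^2\int J
-\epsilon^3\Big(E+2\int\eta\Big)+o(\epsilon^3).\]
The left-hand side is $-\ln a$, up to an imaginary constant. As $\ell\ge0$,
monotone convergence in the Poisson--Jensen formula gives
$\int\ell\zeta^2\md\zeta<\infty$. Comparing coefficients then yields the values
of $c_1,c_2,c_3$.

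\begin{lem}\label{LB}
If $u\in\cE$ and $L[u]$ has the eigenvalue $\lambda_j\in(-1,1)$, then
$E[u]\ge\frac83\kappa_j^3$. Equality forces $u=\me^{\mi\alpha}U_j(\cdot-x_0)$,
and the eigenfunction then has modulus proportional to $\sech\kappa_j(x-x_0)$.
\end{lem}
\begin{proof}
The eigenvalue is removed by double commutation (cf.\ \cite{T}). Drop the index
$j$, and let $\psi$ be the eigenfunction. By \eqref{flux}, $s:=\psi_1/\psi_2$ is
unimodular. Write $u\overline s=f+\mi(\lambda+\beta)$ with $f,\beta$ real, and
set $n:=|\psi|^2/\int_x^\infty|\psi|^2$. Then
\[\psi_2'/\psi_2=f-\mi\beta,\qquad s'=2\mi\beta s,\qquad n'=2fn+n^2.\]
By \eqref{H}, $\psi''=(\kappa^2+V)\psi$, where $\int_x^{x+1}|V|\to0$. Perron's
theorem on asymptotically constant systems gives $\psi'\pm\kappa\psi=o(|\psi|)$
as $x\to\pm\infty$. So $(f,\beta,n)$ tends to $(\kappa,0,0)$ at $-\infty$, and
to $(-\kappa,0,2\kappa)$ at $+\infty$.

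Put $\tilde u:=u+ns$ and $\tilde f:=f+n$. Then $|\tilde u|^2=|u|^2+n'$ and
\[\tilde u_x=s\big(\tilde f'-2\beta(\lambda+\beta)
+\mi(\beta'+2\beta\tilde f)\big).\]
The same formula holds without tildes. Subtracting the two energy densities
gives
\[e[\tilde u]-e[u]
=\big(\tfrac23(\tilde f^3-f^3)-2\kappa^2n+2n\beta^2\big)_x.\]
Hence $E[u]=E[\tilde u]+\frac83\kappa^3$. If $E[\tilde u]=0$, then
$\beta'=-2\tilde f\beta$. Since $\beta$ is bounded and
$\tilde f(-\infty)=\kappa>0$, it follows that $\beta\equiv0$. Then $s$ is
constant, $\tilde f\equiv\kappa$ and $n'=n(2\kappa-n)$. So
$f=-\kappa\tanh\kappa(x-x_0)$, which gives both assertions.
\end{proof}

\end{document}
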